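\documentclass[10pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eu}{\mathfrak{e}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Str}{\mathrm{Str}}

\begin{document}

\title{A non-tautological Gromov--Witten cycle over $\mathbb{Q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Introduction.}
Let $X$ be a nonsingular projective variety, and write $\Omega_{g,\beta}(X)\in A^*(\Mb_g)$ for the push-forward of the virtual class of the space $\Mb_g(X,\beta)$ of stable maps. Pandharipande has speculated that this class is tautological whenever $X$ is defined over $\Qb$, or at least whenever $X$ is defined over $\Q$. We show that even the weaker statement is false. We construct a fourfold $X$ over $\Q$ such that, for infinitely many $g$, some class $\Omega_{g,\beta}(X)$ is not algebraically equivalent to a tautological class. The same holds for the sum over the Galois conjugates of $\beta$, which is a cycle class defined over $\Q$. The precise statement is Theorem \ref{main}.

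The first section collects the conjectures, the known cases, and the properties of virtual classes that we need.

In the second section we fix an elliptic curve $E$ with an action of the group $G$ of order three. The graph of a generator gives a class $Z$ in the fiber of $M_{1,17}\to M_{1,1}$ over $[E]$. It is a Heegner cycle of weight $18$, and Zhang's height formula shows that it is not algebraically equivalent to zero.

The fourfold is constructed in the third section. It is a free quotient
$$X=(E\times Y)/G,$$
where $Y$ is the blow-up of a threefold along a closed chain of twelve lines. The chain becomes a square in the quotient, and the monodromy of the elliptic fibration around this square generates $G$.

The fourth section deals with the quantum cohomology of $Y$. Each line gives rise to idempotents, and to leading order the four-point invariants link only the idempotents of adjacent lines.

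In the last section we pull $\Omega_{g,\beta}(X)$ back to boundary strata in which chains of rational curves are attached to a component of genus one. A suitable linear combination of chains goes once around the square. Its two ends then meet the elliptic component at points related by a generator of $G$, and the class $Z$ appears. An appendix checks that two special values of $L$-functions are nonzero.

\section{\bf Review of known facts and conjectures about the classes $\Omega_{g,\beta}(X)$}

Chow groups have rational coefficients, and they are taken over $\Qb\subset\mathbb{C}$. Extending the field to $\mathbb{C}$ does not affect whether a class is zero, or algebraically equivalent to zero.

Let $R^*(\Mb_{g,n})\subset A^*(\Mb_{g,n})$ be the tautological ring, as defined in [FP]. For a stable graph $\cG$ of genus $g$, let
$$\xi_\cG:\prod_v\Mb_{g(v),n(v)}\to\Mb_g$$
be the gluing map. We use two properties of tautological classes.
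\begin{itemize}
\item The map $\xi_\cG^*$ sends $R^*(\Mb_g)$ into the image of $\bigotimes_vR^*(\Mb_{g(v),n(v)})$, see [GP2, Appendix A].
\item A tautological class of positive codimension on $\Mb_{1,n}$ restricts to zero on $M_{1,n}$. This is a special case of the main theorem of [GV].
\end{itemize}
The method of detecting non-tautological classes on strata with components of genus one is due to Graber and Pandharipande [GP2].

The following statement was proposed as a speculation by Levine and Pandharipande [LP].

\begin{conjecture}\label{coh}
For every nonsingular complex projective variety $X$, the image of $\Omega_{g,\beta}(X)$ in cohomology is tautological.
\end{conjecture}

In the Chow ring this fails for some complex curves. Guided by the Bloch--Beilinson conjecture, Pandharipande put forward the following replacement, again as a speculation. Part (A) is from [P1]. It is restated in [P2], where the restriction (B) is suggested.

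\begin{conjecture}\label{chow}
(A) If $X$ is defined over $\Qb$, then $\Omega_{g,\beta}(X)\in R^*(\Mb_g)$.

(B) If $X$ is defined over $\Q$, then $\Omega_{g,\beta}(X)\in R^*(\Mb_g)$.
\end{conjecture}

Both conjectures hold for toric varieties and flag varieties, by localization [GP1]. Conjecture \ref{coh} was proved for curves in [J] and for complete intersections in projective space in [ABPZ]. The closest earlier work on Conjecture \ref{chow} is that of Maulik and Ranganathan [MR], who prove it for complete intersections in products of projective spaces and in many other toric varieties. We will disprove (B).

Let $I^X_{g,n,\beta}\in A^*(\Mb_{g,n}\times X^n)$ be the push-forward of the virtual class of $\Mb_{g,n}(X,\beta)$. We view it as a correspondence from $X^n$ to $\Mb_{g,n}$. The following two results of Behrend hold in the Chow ring.
\begin{itemize}
\item \emph{Splitting} [B1]. The class $\xi_\cG^*\Omega_{g,\beta}(X)$ is obtained by placing $I^X_{g(v),n(v),\beta(v)}$ at each vertex, contracting with the diagonal of $X$ along each edge, and summing over all decompositions $\beta=\sum\beta(v)$.
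\item \emph{The product formula} [B2]. The sum of the classes $I^{X\times Y}_{g,n,\beta}$, over all $\beta$ with projections $\beta'$ and $\beta''$, is the product of the pull-backs of $I^X_{g,n,\beta'}$ and $I^Y_{g,n,\beta''}$.
\end{itemize}

\section{\bf The class $Z$ on $M_{1,17}$}

Let $\omega=e^{2\pi i/3}$, and let $G=\langle\rho\rangle$ be the group of order three. It acts on the elliptic curve
$$E:\ y^2=x^3+1$$
by $\rho(x,y)=(\omega x,y)$. The fixed set $E^G$ consists of three points, one of which is the origin $O$. For an endomorphism $h$ of $E$, let $\Gamma_h\subset E^2$ be its graph. Let $\chi$ be the nontrivial Dirichlet character modulo $3$, and put $\chi(\rho^n)=\chi(n)$.

We compute on a single fiber over $M_{1,1}$, as is done for tautological classes in [T]. Let $U\subset E^{16}$ be the open set where the coordinates are different from each other and from $O$. There is a finite map
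$$\iota:U\to M_{1,17},\qquad (x_1,\dots,x_{16})\mapsto(E;x_1,\dots,x_{16},O).$$

\begin{defn}
The class $Z\in A^9(M_{1,17})$ is $\iota_*(\Gamma_\rho^8|_U)$, where $\Gamma_\rho^8=\Gamma_\rho\times\dots\times\Gamma_\rho\subset E^{16}$.
\end{defn}

The function $y_1-y_2$ on $E^2$ has divisor $\Gamma_1+\Gamma_\rho+\Gamma_{\rho^2}-3(O\times E)-3(E\times O)$. Hence, for $h_1,\dots,h_8\in G$,
\begin{equation}\label{signs}
\iota_*\big((\Gamma_{h_1}\times\dots\times\Gamma_{h_8})|_U\big)=\chi(h_1)\cdots\chi(h_8)\,Z.
\end{equation}
An automorphism of $\Qb$ sends $\Gamma_\rho$ to $\Gamma_\rho$ or to $\Gamma_{\rho^2}$. Since the number of factors is even, \eqref{signs} shows that $Z$ is Galois invariant. The existence of a non-tautological $8$-cycle over $\Q$ on $\Mb_{1,17}$ is predicted in [CKP, Section 6].

To study $Z$ we pass to a Kuga--Sato variety. Let $\mathcal{E}^{16}$ be the sixteenth fiber power of the universal elliptic curve over the open modular curve of full level $15$, and let $W$ be Deligne's nonsingular compactification of it. The group $((\mathbb{Z}/15)^2\rtimes\{\pm1\})^{16}\rtimes S_{16}$ acts on $W$. Consider its character which is trivial on the translations, is the product on $\{\pm1\}^{16}$, and is the sign on $S_{16}$. Let $\varepsilon$ be the corresponding projector. Put
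$$S=\varepsilon\sum(\Gamma_{\sqrt{-3}}-\Gamma_{-\sqrt{-3}})^8\in A^9(W),$$
where the sum is over the fibers with $j$-invariant zero. Up to a nonzero factor, $S$ is the Heegner cycle of weight $18$, level one and discriminant $-3$. Let $\Delta_{18}$ be the unique normalized cusp form of weight $18$ and level one. We quote three results.
\begin{itemize}
\item[(i)] The Hodge structure $\varepsilon H^*(W)$ has types $(17,0)$ and $(0,17)$ only, and the restriction $\varepsilon A^9(W)\to A^9(\mathcal{E}^{16})$ is injective. See [S, Theorems 1.2.1 and 3.1.0]. The second of these theorems allows one to replace $W$ by the fiber power of the N\'eron model. Its cuspidal fibers are disjoint unions of tori of dimension $16$, so they carry no nonzero classes of dimension $8$.
\item[(ii)] The Beilinson--Bloch height $\langle S,S\rangle$ is defined, and it is a nonzero multiple of the derivative of $L(\Delta_{18},s)L(\Delta_{18}\otimes\chi,s)$ at $s=9$. This is the main theorem of [Z] for level one and discriminant $-3$. Here the class number is one and the space of cusp forms has dimension one.
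\item[(iii)] On cycles algebraically equivalent to zero, the height pairing is computed by the N\'eron--Tate pairing of their images in the higher Picard varieties [K]. In particular, such a cycle has height zero if its Abel--Jacobi invariant is torsion.
\end{itemize}

The use of Hodge types in the next proof is standard for such cycles, see [Bl] and [Sc].

\begin{prop}\label{Z}
The class $Z$ is not algebraically equivalent to zero.
\end{prop}
\begin{proof}
By (ii) and the appendix, $\langle S,S\rangle\neq0$. Suppose that $S$ were algebraically equivalent to zero. Its Abel--Jacobi invariant would lie in the subtorus attached to a Hodge substructure of $\varepsilon H^{17}(W)$ of types $(9,8)$ and $(8,9)$. By (i) it would be torsion, which contradicts (iii). So $S$ is not algebraically equivalent to zero.

Let $Z'=\sum\Gamma_\rho^8\in A^9(W)$, summed over the same fibers as $S$. Antisymmetrizing $\Gamma_\rho$ under $\{\pm1\}^2\rtimes S_2$ gives
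$$\tfrac14(\Gamma_\rho-\Gamma_{-\rho}-\Gamma_{\rho^2}+\Gamma_{-\rho^2})=\tfrac14(\Gamma_{\sqrt{-3}}-\Gamma_{-\sqrt{-3}}),$$
because $h\mapsto\Gamma_h-\Gamma_{-h}$ is additive by the theorem of the cube. Therefore $\varepsilon Z'=4^{-8}S$.

Let $\mathcal{U}\subset\mathcal{E}^{16}$ be the complement of the divisors $x_i=O$ and $x_i=x_j$. The pull-back of $Z$ along the \'etale map $\mathcal{U}\to M_{1,17}$ is a positive multiple of $Z'|_{\mathcal{U}}$. If $Z$ is algebraically equivalent to zero, then there is a class $Z''$ on $W$, algebraically equivalent to zero, such that $Z'-Z''$ vanishes on $\mathcal{U}$. Each component of $\mathcal{E}^{16}-\mathcal{U}$ is fixed pointwise by a group element on which our character is $-1$. So $\varepsilon(Z'-Z'')$ vanishes on $\mathcal{E}^{16}$, and hence on $W$ by (i). This gives $S=4^8\varepsilon Z''$, a contradiction.
\end{proof}

\section{\bf The fourfold $X$}

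Let $\rho$ act on $\mathbb{P}^2$ by $(x:y:z)\mapsto(x:\omega y:\omega^2z)$, and diagonally on $P=(\mathbb{P}^2)^4$. The fixed set in $P$ is finite. Let $H_1,\dots,H_4$ be the hyperplane classes, and put $H=\sum H_i$. A \emph{line} is a curve of degree one with respect to $H$.

The three points $a_k=\rho^k(1:1:1)$ are not collinear. Define twelve points $p_j\in P$, for $j\in\mathbb{Z}/12$, by
$$p_0=(a_0,a_0,a_0,a_0),\quad p_1=(a_1,a_0,a_0,a_0),\quad p_2=(a_1,a_1,a_0,a_0),\quad p_3=(a_1,a_1,a_1,a_0),$$
and $p_{j+4}=\rho p_j$. The points $p_{j-1}$ and $p_j$ differ in one coordinate, so they span a line $T_j$. The number $H_i\cdot T_j$ is one if $i\equiv j$ modulo $4$, and zero otherwise. Two different lines $T_j$ and $T_l$ meet only if $l=j\pm1$. Hence $T=\bigcup T_j$ is a nodal cycle of twelve lines, on which $G$ acts freely.

Let the bar denote the conjugation of $\Q(\omega)$. The formula
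$$\sigma(x_1,x_2,x_3,x_4)=(\rho\bar x_1,\bar x_4,\bar x_3,\bar x_2)$$
defines a semilinear involution of $P$ over $\Q(\omega)$. It satisfies
$$\sigma\rho\sigma=\rho^{-1},\qquad \sigma p_j=p_{1-j},\qquad \sigma T_j=T_{2-j}.$$

\begin{lemma}\label{V}
There is a nonsingular threefold $V\subset P$ over $\Q(\omega)$, which is a complete intersection of ample divisors, with the following properties:
\begin{itemize}
\item $V$ contains $T$, it is stable under $G$ and $\sigma$, and $G$ acts freely on it.
\item The $T_j$ are the only lines on $V$.
\item $H^0(T_j,N_{T_j/V}(1))=0$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $A$ be a power of $\cO(H)$ which descends to a very ample bundle on $P/G$. Let $\mathcal{L}_m$ be the space of invariant sections of $A^m$ which vanish on $T$. The involution $\sigma$ acts semilinearly on $\mathcal{L}_m$, so its fixed vectors are Zariski dense. It suffices to show that five general elements of $\mathcal{L}_m$ cut out a threefold with the stated properties, when $m$ is large.

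The map $P\to P/G$ is \'etale along $T$. Hence there is an $m_0$ such that $\mathcal{L}_m$ generates $I_T\otimes A^m$ for $m\geq m_0$. By Bertini's theorem, $V$ misses the fixed points and is nonsingular away from $T$. The differentials of the elements of $\mathcal{L}_m$ span a space of dimension $7$ at a nonsingular point of $T$, and of dimension $6$ at a node. Linear dependence of five of them is a condition of codimension at least two. So $V$ is also nonsingular along the curve $T$.

Let $\ell$ be a line not contained in $T$. Take an element of $\mathcal{L}_{m_0}$ which is nonzero on $\ell$, and multiply it by the monomials in two invariant sections of $A$ which are independent on $\ell$. This shows that $\ell$ imposes at least $m-m_0+1$ conditions on $\mathcal{L}_m$. The lines in $P$ form a family of dimension $8$, and the second property follows.

We have $N_{T_j/P}=\cO(1)\oplus\cO^6$. In an affine coordinate $t$, a section of $N_{T_j/P}(1)$ is given by seven polynomials of degree at most two. A section of $N_{T_j/P}^\vee\otimes A^m$ which vanishes doubly at $p_{j-1}$ and $p_j$ extends by zero to a section of $I_T/I_T^2\otimes A^m$. By Serre vanishing on $P/G$, it is the differential of an element of $\mathcal{L}_m$ for large $m$. Choose the section with components $u,ut^3,\dots,ut^{18}$, where $u$ is a fixed nonzero polynomial with the required zeros. Pairing with it is injective on $H^0(N_{T_j/P}(1))$. This injectivity is an open condition, and it implies the third property.
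\end{proof}

Let $\pi:Y\to V$ be obtained by blowing up first the lines $T_j$ with $j$ odd, and then the proper transforms of the lines $T_j$ with $j$ even. Both $G$ and $\sigma$ preserve the parity of $j$, so they act on $Y$.

\begin{defn}
We put $X=(E\times Y)/G$, and denote the \'etale quotient map by $\tau:E\times Y\to X$.
\end{defn}

The conjugation of $E$ over $\Q(\omega)$ also inverts $\rho$. Together with $\sigma$ it induces a semilinear involution of $X$. By Galois descent, $X$ is a nonsingular, geometrically connected, projective fourfold \emph{defined over} $\Q$.

We record the geometry of the exceptional locus of $\pi$. Let $F_j\subset Y$ be the prime divisor dominating $T_j$, and let $f_j$ be its general fiber over $T_j$. Then $F_j\cdot f_j=-1$, and $F_l\cdot f_j=0$ for $l\neq j$. Let $N_j$ be the normal bundle of the $j^{th}$ center at the moment when it is blown up. It is a subsheaf of $N_{T_j/V}$. By Lemma \ref{V}, both of its summands have degree at most $-2$. For even $j$ we have $F_j=\mathbb{P}(N_j)$. For odd $j$ the divisor $F_j=\pi^{-1}(T_j)$ is the blow-up of $\mathbb{P}(N_j)$ in two points. In both cases $\cO(F_j)|_{F_j}$ is the pull-back of $\cO(-1)$.

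If $j$ is even and $l=j\pm1$, the fiber of $\pi$ over $T_j\cap T_l$ has two components. One is the transversal intersection $F_j\cap F_l$, of class $f_j$. The other has class $f_l-f_j$. Finally, $c_1(Y)=\pi^*c_1(V)-\sum F_j$.

\section{\bf The quantum cohomology ring of $Y$}

To a curve class $\beta$ on $Y$ we attach the monomial
$$Q^\beta=\prod_{i=1}^4Q_i^{H_i\cdot\beta}\,q_i^{-(F_i+F_{i+4}+F_{i+8})\cdot\beta}.$$
It depends only on the $G$-orbit of $\beta$. The indices of $Q_i$ and $q_i$ are read modulo $4$. Let $k$ be the completion of $\Q(q_1,\dots,q_4)$ for the monomial valuation with weights $2,1,2,1$. Put $R=k[[Q_1,\dots,Q_4]]$, and let $\m$ be its maximal ideal. The divisor
$$D=nH-2\sum_{j\ \mathrm{odd}}F_j-\sum_{j\ \mathrm{even}}F_j$$
is ample for large $n$. Therefore the series of genus zero invariants
$$\langle a_1,\dots,a_r\rangle=\sum_\beta Q^\beta\langle a_1,\dots,a_r\rangle_{0,\beta}$$
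lie in $R$. Let $\eta$ be the Poincar\'e pairing. The quantum product on $H^*(Y,R)$ is defined by $\eta(a*b,c)=\langle a,b,c\rangle$, and $G$ acts by $R$-algebra automorphisms.

Let $\cH$ be the even rational cohomology of $Y$, and let $\pt$ be the class of a point. Let $\mu$ be the operator which acts by $i$ on $H^{2i}(Y)$, so that
\begin{equation}\label{skew}
\eta(\mu a,b)+\eta(a,\mu b)=3\eta(a,b).
\end{equation}
For an even class $a$, write $\Str(a)$ for the supertrace of quantum multiplication by $a$ on the whole cohomology. The \emph{quantum Euler class} $\eu\in\cH\otimes R$ is defined by $\eta(\eu,a)=\Str(a)$. It is $G$-invariant.

Let $\Lambda$ be an algebraic closure of the fraction field of $R$. Extend the $\m$-adic order to a valuation $v$ on $\Lambda$, and write $o(1)$ for elements of positive valuation.

It is known in general that the center of a blow-up contributes direct factors to quantum cohomology, see [Ba] for points and [I] for arbitrary centers. We need to know how the factors of different centers interact, and we compute this directly.

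\subsection{The product modulo $\m$}

Put $\nu_j=\pt-q_jf_j$.

\begin{lemma}\label{mod}
The algebra $\cH\otimes R/\m$ is a product of thirteen local algebras. Twelve of them have bases $u_j,\nu_j$, for $j\in\mathbb{Z}/12$, where $\nu_j*\nu_j=0$ and the idempotent $u_j$ is congruent to $F_j/q_j$ modulo $H^4\oplus H^6$. The component of $\eu$ in the remaining factor is a multiple of $\pt$. For $l\neq j$, we have $\eta(\mu u_j,u_l)\neq0$ if and only if $l=j\pm1$.
\end{lemma}
\begin{proof}
Only curves in the fibers of $\pi$ contribute modulo $\m$. A general point meets none of them. A class in $H^4$ is represented by a real $2$-cycle which meets the exceptional locus in finitely many points of general fibers, and two such cycles can be chosen to meet different fibers. So an invariant of nonzero degree vanishes if it has an insertion $\pt$, or two insertions from $H^4$. If there is one insertion $c\in H^4$ and the others are divisors, then only the classes $f_j$ contribute, by the dimension formula. The general fibers of $F_j$ have normal bundle $\cO\oplus\cO(-1)$, and $F_j\cdot c$ of them meet $c$.

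It follows that $J=(H^4\oplus H^6)\otimes k$ is an ideal of square zero, and that
$$F_j*c=(F_j\cdot c)\,\nu_j,\qquad a*b\equiv\sum_jq_j(a\cdot f_j)(b\cdot f_j)F_j\pmod J$$
for $c\in H^4$ and $a,b\in H^2$. Modulo $J$, the classes $F_j/q_j$ are orthogonal idempotents, and $\pi^*H^2(V)$ multiplies $H^2$ to zero. The idempotents lift uniquely to idempotents $u_j$, and $u_j*J=k\nu_j$. The remaining factor is local and contains $\pt$. In this factor, both $\pt$ and the component of $\eu$ are orthogonal to the maximal ideal. Hence the latter is a multiple of the former.

Let $l\neq j$. The class $u_j*F_l$ lies in $J$, so it equals $x\nu_j$, where $x=\eta(u_j,F_l)$. Since $F_j*F_l\in J$, we get
$$q_jx=\eta(F_j,u_j*F_l)=\eta(u_j,F_j*F_l)=\langle F_j,F_j,F_l\rangle/q_j.$$
We also have $\eta(u_j,u_l)=0$, and neither class has a component in $H^0$. Therefore
$$\eta(\mu u_j,u_l)=\eta((\mu-1)u_j,u_l)=x/q_l=\langle F_j,F_j,F_l\rangle/q_j^2q_l.$$
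If $l\neq j\pm1$, no fiber of $\pi$ meets both $F_j$ and $F_l$, so this is zero modulo $\m$. If $j$ is even and $l=j\pm1$, the classical term of $\langle F_j,F_j,F_l\rangle$ is $F_j\cdot f_j=-1$, and the other terms have positive valuation in $k$. The case of odd $j$ follows from \eqref{skew}.
\end{proof}

\subsection{The product modulo $\m^2$}

By Lemma \ref{V}, a connected curve in $Y$ of $H$-degree one lies over one of the lines $T_j$. It cannot pass through a general point, and it cannot meet general fibers over two different lines. Hence
\begin{equation}\label{local}
\pt*\pt\equiv\pt*f_j\equiv f_j*f_l\equiv0\pmod{\m^2}\qquad\text{for } l\neq j.
\end{equation}
We need one invariant of degree one to be nonzero. We find it by localizing an Euler class with a section of the dual obstruction bundle, in the manner of [KL].

\begin{lemma}\label{line}
We have $\langle H,f_j,f_j\rangle\equiv\gamma_jQ_j$ modulo $\m^2$, where $\gamma_j\in k$ is nonzero.
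\end{lemma}
\begin{proof}
Only curves of $H$-degree one over $T_j$ contribute modulo $\m^2$. So it suffices to find one monomial of $H$-degree one whose coefficient is nonzero. Write $F=F_j$.

The bundle $\omega_{T_j}\otimes N_j^\vee$ is globally generated of rank two, so a general section $s$ vanishes nowhere. View $s$ as a section of $\pi^*\omega_{T_j}\otimes\cO(-F)$ on $F$. Its divisor $B$ is a section of $F\to T_j$, with
$$B^2\geq0,\qquad F\cdot B=-B^2-2.$$
Put $\beta=B+2f_j$, and consider the $2$-pointed stable maps $\varphi:C\to Y$ of genus zero which lie over $T_j$ and have monomial $Q^\beta$. They have the same intersection numbers as $\beta$ with $D$, $F_{j-1}$, $F_j$ and $F_{j+1}$.

All these maps land in $F$. For odd $j$ this is clear. For even $j$, the only curves over $T_j$ outside $F$ are the two curves of class $f_{j\pm1}-f_j$. The divisor $F_{j\pm1}$ has degree $-1$ on the corresponding one, degree $1$ on a section of $F$, and degree $0$ on $f_j$. Since $F_{j\pm1}\cdot\beta=1$, these two curves do not occur.

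The bundle $\varphi^*\cO(F)$ has nonpositive degree on every component of $C$, and its total degree is $-B^2-4$. So it has no sections. The virtual class is therefore obtained from that of maps to $F$ by capping with the Euler class of the bundle $\mathrm{Ob}$ with fibers $H^1(C,\varphi^*\cO(F))$. This bundle has rank $B^2+3$. The class $f_j$ restricts to minus the class of a point on $F$. Hence the coefficient of $Q^\beta$ is, up to sign, the virtual integral over maps to $F$ of
$$e(\mathrm{Ob}^\vee)\cdot\mathrm{ev}_1^*[y_1]\cdot\mathrm{ev}_2^*[y_2],$$
where $y_1,y_2\in F$ are general points.

By Serre duality, $\varphi^*s\in H^0(C,\omega_C\otimes\varphi^*\cO(-F))$ defines a section of $\mathrm{Ob}^\vee$. It vanishes exactly when the component of $C$ which dominates $T_j$ maps onto $B$. If in addition the markings map to $y_1$ and $y_2$, then the image contains $B$ and the fibers through these two points. These three curves use up the whole $D$-degree. So there is exactly one such map. It is an embedding, and $T_F$ is globally generated on each of its three components. Thus the space of maps to $F$ is nonsingular there, of the expected dimension $B^2+7$. The integral is the multiplicity of an isolated zero of $B^2+7$ equations on this nonsingular germ, and it is positive.
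\end{proof}

\subsection{The idempotents}

\begin{prop}\label{idem}
There are orthogonal idempotents $e_j\in\cH\otimes\Lambda$, for $j\in\mathbb{Z}/12$, with the following properties.

(a) Each $e_j$ spans a one-dimensional direct factor of $H^*(Y,\Lambda)$, and $\rho e_j=e_{j+4}$.

(b) We have $\eu*e_j=\delta_je_j$, where $\delta_j=\eta(e_j,e_j)^{-1}$. The elements $\delta_1,\dots,\delta_4$ are distinct, and $\Pi_i=e_i+e_{i+4}+e_{i+8}$ is a polynomial of degree at most $17$ in $\eu$, with coefficients in $\Lambda$.

(c) For $l\equiv j+1$ modulo $4$ we have
$$\langle e_j,e_l,\eu,\eu\rangle=(\delta_j-\delta_l)^2c_{j,l},$$
where $v(c_{j,l})=0$ if $l=j+1$, and $c_{j,l}=o(1)$ if $l=j+5$ or $l=j+9$.
\end{prop}
\begin{proof}
(a) Since $R$ is complete, $u_j$ lifts uniquely to an idempotent $\hat u_j\in\cH\otimes R$. The corresponding factor is free, with basis $\hat u_j$ and $\hat\nu_j=\hat u_j*\nu_j$. Write
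$$\hat\nu_j*\hat\nu_j=\alpha_j\hat u_j+\alpha_j'\hat\nu_j,\qquad H*\hat u_j=b_j\hat\nu_j+b_j'\hat u_j.$$
Then $\alpha_j,\alpha_j',b_j'\in\m$. Modulo $\m$ we have $\eta(u_j,\nu_j)=1$, $\eta(\nu_j,\nu_j)=0$ and $H*\nu_j=0$. Using \eqref{local} and Lemma \ref{line}, we obtain
$$b_j\alpha_j\equiv\langle H,\hat\nu_j,\hat\nu_j\rangle\equiv\langle H,\nu_j,\nu_j\rangle\equiv q_j^2\gamma_jQ_j\pmod{\m^2}.$$
So $\alpha_j$ is a nonzero multiple of $Q_j$ modulo $\m^2$. Choose square roots $\lambda_j$ of $4\alpha_j+\alpha_j'^2$, with $\lambda_{j+4}=\lambda_j$. They have valuation $1/2$. Over $\Lambda$ the factor splits, with idempotents
\begin{equation}\label{e}
e_j^\pm=\Big(\frac12\mp\frac{\alpha_j'}{2\lambda_j}\Big)\hat u_j\pm\frac{\hat\nu_j}{\lambda_j}.
\end{equation}
Put $e_j=e_j^+$. Let $e$ be one of the $e_j^\pm$, and let $x,y\in e*H^*(Y,\Lambda)$ be odd. Then $x*y$ is a nilpotent element of $\Lambda e$, so it is zero, and $\eta(x,y)=0$. The pairing is nondegenerate on this factor. Hence the factor has no odd part.

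(b) By (a) we have $\eta(\eu,e_j^\pm)=1$. So the eigenvalue of $\eu$ on $e_j^\pm$ is
$$\eta(e_j^\pm,e_j^\pm)^{-1}=\eta(e_j^\pm,1)^{-1}=\pm\lambda_j(1+o(1)).$$
It depends only on the sign and on $j$ modulo $4$. These eight values are distinct, because the linear terms of $\lambda_1^2,\dots,\lambda_4^2$ involve different variables.

Let $\psi:\cH\otimes R\to\Lambda$ be an $R$-algebra homomorphism which kills all $\hat u_j$. Its values are integral over $R$, so they have nonnegative valuation. By \eqref{local} we have $v(\psi(\pt))\geq1$. Lemma \ref{mod} then gives $v(\psi(\eu))\geq1$, so that $\psi(\eu)\neq\delta_i$. This shows that $\Pi_i$ is a spectral projector of $\eu$, and hence a polynomial in $\eu$. By the Lefschetz theorem, the classes $H_i$ and $F_j$ form a basis of $H^2(Y)$. So the subalgebra $\cH^G\otimes\Lambda$, which contains $\eu$, has dimension $1+8+8+1=18$. This bounds the degree.

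(c) Write $e=e_j$ and $e'=e_l$, and put $c_{j,l}=\langle e,e,e,e'\rangle$. Let $x(e)$ denote the eigenvalue of an even class $x$ on $e$. The WDVV equation says that
$$\langle a*b,c,y,x\rangle+\langle a,b,c*y,x\rangle$$
is symmetric in $b$ and $c$. Taking $a=b=e$ and $c=e'$ gives
$$\langle e,e',y,x\rangle=(y(e)-y(e'))\langle e,e',e,x\rangle.$$
Applying this twice, we get
$$\langle e,e',y,x\rangle=(y(e)-y(e'))(x(e)-x(e'))\,c_{j,l}.$$
The case $x=y=\eu$ is the stated formula. The divisor equation and the dimension formula give
$$\langle c_1,a,b,c\rangle=\langle\mu a,b,c\rangle+\langle a,\mu b,c\rangle+\langle a,b,\mu c\rangle-3\langle a,b,c\rangle,$$
where $c_1=c_1(Y)$. For $a=b=e$ and $c=e'$, using \eqref{skew}, this becomes
$$(c_1(e)-c_1(e'))\,c_{j,l}=-\eta(\mu e,e').$$
By Lemma \ref{mod}, the first factor is $q_l-q_j+o(1)$, which has valuation zero.

It remains to compute $\eta(\mu e_j,e_l)$ from \eqref{e}. For $x=\pt$ or $x=f_j$, Lemma \ref{mod} and \eqref{local} give
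$$\eta(x,\hat u_l)\in\m,\qquad \eta(x,\hat\nu_l)=\eta(x*\nu_l,\hat u_l)\in\m^2.$$
The same holds with $j$ and $l$ interchanged. The classes $\nu_j$ and $\mu\nu_j$ are combinations of $\pt$ and $f_j$, and $\eta(\mu\nu_j,\nu_l)=0$. Using \eqref{skew}, we see that $\eta(\mu\hat\nu_j,\hat u_l)$ and $\eta(\mu\hat u_j,\hat\nu_l)$ lie in $\m$, and that
$$\eta(\mu\hat\nu_j,\hat\nu_l)\equiv\eta(\mu\nu_j,\hat\nu_l)+\eta(\mu\hat\nu_j,\nu_l)\equiv0\pmod{\m^2}.$$
Since $v(\lambda_j)=v(\lambda_l)=1/2$, it follows that
$$\eta(\mu e_j,e_l)=\tfrac14\eta(\mu u_j,u_l)+o(1).$$
The last statement of Lemma \ref{mod} finishes the proof.
\end{proof}

\subsection{Going around the square}

Define two $G$-equivariant operators on $H^*(Y,R)$ by
$$\mathsf{L}a=\eu*a,\qquad \eta(\mathsf{M}a,b)=\langle a,b,\eu,\eu\rangle.$$
A \emph{word} is a nonempty finite sequence of the letters $\mathsf{L}$ and $\mathsf{M}$. It also denotes the composite operator.

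\begin{defn}
For an even $G$-equivariant operator $w$ and $h\in G$, let $t(w,h)$ be the even class such that $\eta(t(w,h),a)$ is the supertrace of $x\mapsto a*hw(x)$. Put $t^\pm(w)=t(w,\rho)\pm t(w,\rho^2)$, and
$$\Phi(w_1,\dots,w_9)=\Str\big(t^-(w_1)*\dots*t^-(w_8)*t^+(w_9)\big).$$
\end{defn}

In other words, $t(w,h)$ is the quantum product of the two K\"unneth factors of the correspondence $hw$.

\begin{prop}\label{Phi}
There are words with $\Phi(w_1,\dots,w_9)\neq0$, each of which has four letters $\mathsf{M}$ and at most $85$ letters $\mathsf{L}$. There are also arbitrarily long words with $\Phi(w_1,\dots,w_9)\neq0$.
\end{prop}
\begin{proof}
Let $\Pi_i$ act by quantum multiplication, and consider the operator
$$\Theta=\Pi_1\mathsf{M}\,\Pi_4\mathsf{M}\,\Pi_3\mathsf{M}\,\Pi_2\mathsf{M}\,\Pi_1.$$
By Proposition \ref{idem}(b), it is a $\Lambda$-linear combination of words of the stated size. For $j\equiv i$ modulo $4$, Proposition \ref{idem}(c) gives
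$$\Pi_{i+1}\mathsf{M}e_j=\delta_{i+1}(\delta_i-\delta_{i+1})^2\big(c_{j,j+1}e_{j+1}+o(1)e_{j+5}+o(1)e_{j+9}\big).$$
The factor in front is nonzero and depends only on $i$. After four steps we find
$$\Theta e_1=\kappa_0e_1+\kappa_1e_5+\kappa_2e_9,\qquad v(\kappa_1)<v(\kappa_2).$$
The operator $\Theta$ commutes with $\rho$, and it vanishes on the orthogonal complement of $e_1,e_5,e_9$. Hence $t(\Theta,\rho)=\kappa_2\delta_1\Pi_1$ and $t(\Theta,\rho^2)=\kappa_1\delta_1\Pi_1$. Therefore
$$\Phi(\Theta,\dots,\Theta)=3\delta_1^9(\kappa_2-\kappa_1)^8(\kappa_1+\kappa_2)\neq0.$$
The first claim follows, because $\Phi$ is multilinear. For the second, replace $\Theta$ by $\mathsf{L}^n\Theta=\delta_1^n\Theta$.
\end{proof}

\section{\bf The classes $\Omega_{g,\beta}(X)$}

The line bundles on $Y$ used in the definition of $Q^\beta$ are $G$-linearized, so they descend to $X$. This defines $Q^\beta$ for curve classes on $X$. The divisor $O\times Y$ descends to a divisor $\theta$ on $X$. We consider the series
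$$\Omega_g=\sum_{\theta\cdot\beta=1}Q^\beta\,\Omega_{g,\beta}(X).$$
Since $\theta+D$ is ample, the coefficient of each monomial is a finite sum.

\begin{defn}
The \emph{chain} of a word is a path of vertices of genus zero, one for each letter, with a free half-edge at each end. We attach one tail to each vertex $\mathsf{L}$ and two tails to each vertex $\mathsf{M}$, where a \emph{tail} is a vertex of genus one and valence one.

Given words $w_1,\dots,w_9$, let $\cG$ be the following stable graph. It has a central vertex of genus one with $17$ half-edges. For $i\leq8$, the half-edges $2i-1$ and $2i$ are joined by the chain of $w_i$. The last half-edge is joined to a trivalent vertex of genus zero, whose other two half-edges are joined by the chain of $w_9$. The genus $g$ of $\cG$ is ten plus the number of tails.

We define $r_\cG:A^*(\Mb_g)\to A^9(M_{1,17})$ as follows. Pull back by $\xi_\cG$, push forward to the central factor $\Mb_{1,17}$, restrict to $M_{1,17}$, and take the part of codimension $9$.
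\end{defn}

The map $r_\cG$ is Galois equivariant and respects algebraic equivalence. By the two properties recalled in the first section, it vanishes on $R^*(\Mb_g)$.

Call a stable map $C\to X$ \emph{twisted} if the $G$-cover $\widetilde C=C\times_X(E\times Y)$ is connected. This condition is open and closed. An untwisted map has three lifts to $E\times Y$, and the obstruction theories agree because $\tau$ is \'etale. So the untwisted maps contribute $\frac13\tau_*I^{E\times Y}_{g,n}$ to $I^X_{g,n}$. Here and below $\tau$ is applied in every factor, and we sum over curve classes with the weights $Q^\beta$. Maps of genus zero are never twisted.

\begin{lemma}\label{twisted}
A twisted stable map of genus one has image in $\tau(E^G\times Y)$.
\end{lemma}
\begin{proof}
The map $\widetilde C\to E$ is equivariant, so it suffices to show that it is constant. This is clear if all components of $\widetilde C$ are rational. Otherwise there is exactly one elliptic component. The group $G$ acts freely on it, hence by translations. The pull-back of $dx/y$ to this component is then invariant under $\rho$, and it is also multiplied by $\omega$. So it is zero.
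\end{proof}

\begin{prop}\label{restrict}
We have $r_\cG(\Omega_g)=c\,\Phi(w_1,\dots,w_9)\,Z$, where $c$ is a nonzero rational number.
\end{prop}
\begin{proof}
By splitting, $r_\cG(\Omega_g)$ is obtained by applying $I^X_{1,17}$ to the class $z$ on $X^{17}$ which results from contracting all the other vertices of $\cG$. We keep the terms of total $\theta$-degree one. We first describe $\tau^*z$.

By the product formula, a vertex of genus zero and valence $n$ contributes, on $(E\times Y)^n$, the product of the small diagonal of $E^n$ with the corresponding class for $Y$. A tail contributes a class whose pull-back to $E\times Y$ is a sum of external products. For untwisted maps this follows from the product formula, since the coarse space of $\Mb_{1,1}$ is $\mathbb{P}^1$. For twisted maps it follows from Lemma \ref{twisted}, and in that case the factor on $E$ is a zero-cycle.

The virtual class of $\Mb_{1,1}(E,0)$ is minus the Hodge class, which has degree $1/24$ on $\Mb_{1,1}$. Also, splitting along a totally degenerate curve shows that the part of $I^Y_{1,n}(a_1,\dots,a_n)$ in $H^0(\Mb_{1,n})$ is
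\begin{equation}\label{trace}
\Str(a_1*\dots*a_n).
\end{equation}
Hence an untwisted tail of $\theta$-degree zero contributes the product of $1_E$ with a class on $Y$, whose image in cohomology is $-\eu/24$. Call such a tail \emph{plain}.

The pull-back of the diagonal of $X$ is the sum of the graphs of the three elements of $G$. If all tails are plain, it follows that $\tau^*z$ is a nonzero constant times
\begin{equation}\label{z}
\sum_{h\in G^9}z_E(h)\times z_Y(h),\qquad z_E(h)=\Gamma_{h_1}\times\dots\times\Gamma_{h_8}\times(\Gamma_{h_9}\cdot\Gamma_1)\in A^9(E^{17}).
\end{equation}
Here $z_Y(h)$ is a class on $Y^{17}$. Its image in cohomology is the external product of the correspondences $h_1w_1,\dots,h_8w_8$ and the class $t(w_9,h_9)$. The class $\Gamma_{h_9}\cdot\Gamma_1$ on $E$ is zero if $h_9=1$, and it is $[E^G]$ otherwise. If some tails are not plain, $\tau^*z$ is still a sum of external products, in which $z_E(h)$ is multiplied by classes coming from these tails. So the factor on $E^{17}$ always has codimension at least $9$, and at least $10$ if a tail is twisted.

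Now consider the central vertex. If its map is twisted, the evaluation map lands in $\tau(E^G\times Y)^{17}$, and $z$ restricts to zero there. If it is untwisted of $\theta$-degree zero, the evaluation map of the lift projects to the small diagonal of $E^{17}$. Classes of codimension at least $9$ vanish on this curve. So only untwisted maps of $\theta$-degree one contribute, and then all tails have $\theta$-degree zero.

For these maps the product formula gives a sum of terms
$$I^E_{1,17,1}(z_E)\cdot I^Y_{1,17}(z_Y).$$
The space $\Mb_{1,17}(E,1)$ has virtual dimension $17$, so the first factor has the same codimension as $z_E$. In codimension $9$ we are therefore left with the terms \eqref{z}, and only the part of codimension zero of the second factor matters. This part can be computed in cohomology. By \eqref{trace}, it is
$$\Str\big(t(w_1,h_1)*\dots*t(w_9,h_9)\big).$$

Over $M_{1,17}$, the space $\Mb_{1,17}(E,1)$ is the space of $17$ distinct points of $E$, which is nonsingular of the expected dimension. Translation by a point of $E^G$ preserves every $\Gamma_{h_i}$. By \eqref{signs}, the restriction of $I^E_{1,17,1}(z_E(h))$ to $M_{1,17}$ is thus
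$$3\chi(h_1)\cdots\chi(h_8)\chi(h_9)^2\,Z.$$
Summing over $h\in G^9$ gives the formula.
\end{proof}

Choose words as in Proposition \ref{Phi}. The genus of $\cG$ can be taken to be at most $10+9(85+8)=847$, or to be arbitrarily large. By Proposition \ref{restrict}, the coefficient of some monomial in $\Omega_g$ is sent by $r_\cG$ to a nonzero multiple of $Z$. Since $Z$ is Galois invariant, the same is true for the sum of the Galois conjugates of this coefficient.

The Galois group of $\Q$ permutes the spaces $\Mb_g(X,\beta)$ and their virtual classes, with finite orbits. So the sum just formed is a linear combination of sums of the classes $\Omega_{g,\beta}(X)$ over Galois orbits. By Proposition \ref{Z}, the image under $r_\cG$ of one of these orbit sums is not algebraically equivalent to zero. The same then holds for one of its terms. Since $r_\cG$ kills all tautological classes, we have proved the following.

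\begin{thm}\label{main}
The variety $X$ is a nonsingular projective fourfold defined over $\Q$. For infinitely many $g$, the smallest of which is at most $847$, there is a curve class $\beta$ on $X$ with the following properties.

(a) The class $\Omega_{g,\beta}(X)\in A^*(\Mb_g)$ is not algebraically equivalent to a tautological class.

(b) The same is true for the sum of the classes $\Omega_{g,\beta'}(X)$ over the Galois conjugates $\beta'$ of $\beta$, which is a class defined over $\Q$.

In particular, both parts of Conjecture \ref{chow} are false.
\end{thm}

\begin{rem}
The class $Z$ is supported in one fiber of a topologically locally trivial fibration over the non-compact curve $M_{1,1}$. It is therefore homologically trivial, and the argument leaves Conjecture \ref{coh} open.
\end{rem}

\section{\bf Appendix: Two special values of $L$-functions}

We show that $L(\Delta_{18},s)L(\Delta_{18}\otimes\chi,s)$ has a simple zero at $s=9$. In terms of the discriminant and the Eisenstein series of weight six,
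$$\Delta_{18}=\Delta E_6=\sum a_nq^n=q-528q^2-4284q^3+147712q^4-1025850q^5+\cdots.$$
From $\Delta_{18}(i/y)=-y^{18}\Delta_{18}(iy)$ we get
$$(2\pi)^{-s}\Gamma(s)L(\Delta_{18},s)=\int_1^\infty\Delta_{18}(iy)(y^s-y^{18-s})\frac{dy}{y}.$$
This vanishes at $s=9$, with derivative $2\int_1^\infty\Delta_{18}(iy)y^8\log y\,dy$. The function $\Delta(iy)$ is positive. The function $E_6(iy)$ is increasing and vanishes at $y=1$. So the derivative is positive.

The twist $\Delta_{18}\otimes\chi$ has level $9$ and root number $-\chi(-1)=1$. Hence
$$(3/2\pi)^9\,\Gamma(9)L(\Delta_{18}\otimes\chi,9)=2\sum_{n\geq1}\chi(n)a_nJ_n,\qquad J_n=\int_1^\infty e^{-2\pi ny/3}y^8\,dy.$$
Since $2\pi/3<2.1$, we have $J_1>8!/(2.1)^9-1/9>50$. The terms with $2\leq n\leq6$ are nonnegative. For $n\geq7$ we use Deligne's bound $|a_n|\leq2n^9$, together with $y^8\leq e^{8(y-1)}$ and $2\pi/3>2$. This gives
$$|a_n|J_n\leq\frac{2n^9e^{-2n}}{2n-8}.$$
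The right side is less than $12$ for $n=7$, and the ratio of consecutive terms is less than $(8/7)^9e^{-2}<1/2$. So these terms add up to less than $24$, and $L(\Delta_{18}\otimes\chi,9)>0$.

\begin{thebibliography}{ABPZ}
\bibitem[ABPZ]{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande, D. Zvonkine, \emph{Gromov--Witten theory of complete intersections via nodal invariants}, J. Topol. 16 (2023).
\bibitem[Ba]{Ba} A. Bayer, \emph{Semisimple quantum cohomology and blowups}, Int. Math. Res. Not. (2004).
\bibitem[B1]{B1} K. Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. 127 (1997).
\bibitem[B2]{B2} K. Behrend, \emph{The product formula for Gromov--Witten invariants}, J. Algebraic Geom. 8 (1999).
\bibitem[Bl]{Bl} S. Bloch, \emph{Algebraic cycles and values of $L$-functions}, J. Reine Angew. Math. 350 (1984).
\bibitem[CKP]{CKP} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton, J. Schmitt, \emph{A new tautological relation on $\overline{\mathcal{M}}_{2,14}$ in cohomology}, arXiv:2611.17536.
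\bibitem[FP]{FP} C. Faber, R. Pandharipande, \emph{Relative maps and tautological classes}, J. Eur. Math. Soc. 7 (2005).
\bibitem[GP1]{GP1} T. Graber, R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).
\bibitem[GP2]{GP2} T. Graber, R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).
\bibitem[GV]{GV} T. Graber, R. Vakil, \emph{Relative virtual localization and vanishing of tautological classes on moduli spaces of curves}, Duke Math. J. 130 (2005).
\bibitem[I]{I} H. Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.
\bibitem[J]{J} F. Janda, \emph{Gromov--Witten theory of target curves and the tautological ring}, Michigan Math. J. 66 (2017).
\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem[K]{K} K. K\"unnemann, \emph{Higher Picard varieties and the height pairing}, Amer. J. Math. 118 (1996).
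\bibitem[LP]{LP} M. Levine, R. Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. 176 (2009).
\bibitem[MR]{MR} D. Maulik, D. Ranganathan, \emph{Gromov--Witten theory, degenerations, and the tautological ring}, arXiv:2510.04779.
\bibitem[P1]{P1} R. Pandharipande, \emph{Open problems (for AGNES)}, arXiv:1004.3259.
\bibitem[P2]{P2} R. Pandharipande, \emph{A calculus for the moduli space of curves}, Proc. Sympos. Pure Math. 97.1 (2018).
\bibitem[Sc]{Sc} C. Schoen, \emph{Complex multiplication cycles on elliptic modular threefolds}, Duke Math. J. 53 (1986).
\bibitem[S]{S} A. J. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
\bibitem[T]{T} M. Tavakol, \emph{The tautological ring of $M_{1,n}^{ct}$}, Ann. Inst. Fourier 61 (2011).
\bibitem[Z]{Zh} S. Zhang, \emph{Heights of Heegner cycles and derivatives of $L$-series}, Invent. Math. 130 (1997).
\end{thebibliography}

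\end{document}
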